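\documentclass[a4paper,onecolumn,11pt]{IEEEtran}

\usepackage{amsmath,amssymb}
\usepackage{amsthm}
\allowdisplaybreaks

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\eps}{\varepsilon}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\jet}{\mathrm{jet}}
\newcommand{\ed}{\mathrm{ed}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Soft Decoding of AG Codes via Interpolation, \\ with Order-Optimal Codes \\ for Edit Errors and High Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

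\begin{abstract}
We give a polynomial time soft-decision list decoder for explicit subcodes of algebraic geometry codes. On Garcia--Stichtenoth curves over a large fixed field, it needs essentially twice the information-theoretic minimum of redundancy, however the uncertainty is spread over the coordinates. This settles two construction problems. For every fixed $\delta$, we obtain explicit binary codes of rate $1-O(\delta\log(1/\delta))$ that correct a fraction $\delta$ of insertions and deletions. For every small fixed $\eps$, we obtain explicit codes of rate $\Omega(\eps)$ over an alphabet of size $\mathrm{poly}(1/\eps)$ that are list decodable from a fraction $1-\eps$ of errors with lists of size $O(1/\eps)$. The redundancy of the former codes, and the rate and list size of the latter, are optimal up to constant factors. All the codes are constructed, encoded and decoded in deterministic polynomial time.
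\end{abstract}

\section{Introduction}

Interpolation is one of the basic methods for decoding algebraic geometry codes. Lee, Bras-Amor\'os, and O'Sullivan \cite{LBO} showed that, together with majority voting, it decodes plane AG codes up to half of the order bound. With multiplicities, it gives the list decoder of Guruswami and Sudan \cite{GS}. With unequal multiplicities, it gives the soft-decision decoder of Koetter and Vardy \cite{KV}, carried over to Hermitian codes in \cite{LO}. How close the method can come to the information-theoretic limit has been the underlying question throughout.

The question is most sharply posed for soft decoding. Suppose the decoder is given a probability distribution $\pi_i$ on $\F_q$ for each coordinate $1\le i\le n$, and must find every codeword $c$ with
\begin{equation}\label{eq:cost}
	\sum_{i=1}^n\log_q\frac{1}{\pi_i(c_i)}\le\alpha n.
\end{equation}
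At most $q^{\alpha n}$ vectors satisfy \eqref{eq:cost}, so a random code of rate just below $1-\alpha$ has short lists. Hamming balls show that no higher rate is possible. The classical interpolation decoders are far from this limit. If each $\pi_i$ is uniform on $q^\alpha$ symbols, they require a rate below $q^{-\alpha}$. Concatenated codes do well when all coordinates are equally uncertain, but an adversary need not make them so. Multilevel constructions such as \cite{GR} therefore reserve separate parity checks for each level of uncertainty, and at high rates they lose a logarithmic factor in redundancy.

In this paper, we show that interpolation comes within a factor of two of the limit. For $q=p^2$ with $p$ a large fixed prime, we construct linear subcodes of the Garcia--Stichtenoth codes of rate $1-2\alpha-\eps$, for which all codewords satisfying \eqref{eq:cost} are found in polynomial time (Theorem \ref{thm:entropy}). We draw two consequences.

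The first concerns binary codes that correct a fraction $\delta$ of worst-case insertions and deletions. The optimal rate is $1-\Theta(\delta\log(1/\delta))$. The best explicit and efficiently decodable codes known to us, due to Cheng, Jin, Li, and Wu \cite{CJLW} and to Haeupler \cite{Hae}, have rate $1-O(\delta\log^2(1/\delta))$. Theorem \ref{thm:edit} removes the extra logarithm for every fixed $\delta$.

The second concerns list decoding from a fraction $1-\eps$ of errors. Matching random codes in this regime has been a goal since the work of Guruswami and Indyk \cite{GI}; its history is given by Li and Mao \cite{LM}. Theorem \ref{thm:noise} attains the optimal order of the rate and of the list size, over an alphabet of polynomial size. Table \ref{tab} compares it with earlier explicit codes.

\begin{table}[ht]
\centering
\[
\begin{array}{|l|c|c|c|}
\hline
 & \text{rate} & \text{alphabet size} & \text{list size}\\\hline
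\text{random codes} & \Omega(\eps) & O(\eps^{-2}) & O(1/\eps)\\\hline
\text{\cite{GRZ}} & \Omega(\eps) & (1/\eps)^{O(1/\eps^2)} & \exp(\mathrm{poly}(1/\eps))\\
\text{\cite{BCC}} & \Omega(\eps) & (1/\eps)^{O(1/\eps^2)} & \mathrm{poly}(1/\eps)\\
\text{\cite{JMST}} & \Omega(\eps) & \exp\exp(\mathrm{poly}(1/\eps)) & O(1/\eps)\\
\text{\cite{LM}} & \Omega(\eps) & \exp(\mathrm{polylog}(1/\eps)) & \exp\exp\exp(\log^*n)\\
\text{\cite{LM}} & \Omega(\eps^2) & \exp(\mathrm{polylog}(1/\eps)) & O(1/\eps)\\
\text{Theorem \ref{thm:noise}} & \Omega(\eps) & O(\eps^{-5}) & O(1/\eps)\\\hline
\end{array}
\]
\caption{Codes list decodable from a fraction $1-\eps$ of errors}\label{tab}
\end{table}

Our starting point is the method of hidden derivatives, by which Brakensiek, Chen, Putterman, Zhang, and Zheng \cite{BCPZZ} recently decoded Reed--Solomon codes up to capacity; see also \cite{Jer,HKS}. The idea of interpolating a differential equation, with a weighted bound on its monomials, is theirs. Those decoders need a characteristic larger than the dimension of the code, and in fixed characteristic the lists can be superpolynomial \cite{AGG}. We add three things. The first is a count of the interpolation conditions on any curve, sharp enough to turn multiplicities into log-likelihoods. The second is that, in a fixed characteristic $p$, the solutions have few possible Taylor expansions of length $p$ at each point. We then pass to a subcode defined by such expansions, in the spirit of Guruswami and Xing \cite{GX}. The third is a single differential equation in several unknown functions that holds on every list. It does not depend on the received vector, so the subcode can be chosen against it in advance. This gives the optimal list size.

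Section \ref{sec:prelim} fixes notation; for algebraic function fields we follow \cite{Sti}. Section \ref{sec:dec} presents the decoder and proves it for an arbitrary curve. Section \ref{sec:gs} specializes to Garcia--Stichtenoth curves, and Section \ref{sec:edit} treats insertions and deletions. Section \ref{sec:final} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Let $X$ be a smooth, absolutely irreducible projective curve of genus $g$ over $\F=\F_q$, of characteristic $p$. Let $K$ be its function field and $P_\infty$ a rational point. We write $L_u=L(uP_\infty)$, so that $\dim L_u\ge u+1-g$ for every integer $u$.

Choose a function $x$ whose only pole is $P_\infty$, of an order in $\set{2g+1,2g+2}$ that is prime to $p$. The only pole of $dx$ is $P_\infty$, of order at most $2g+3$. Hence the zero divisor $B$ of $dx$ has degree at most $4g+1$. Let $D=d/dx$. Note that $D^p=0$, since $D^p$ is a derivation that kills $x$.

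\begin{lem}\label{lem:eta}
Let $c=9g+2$. There is a nonzero $\eta\in K$ such that $\eta^jD^jf\in L_{u+jc}$ for all $f\in L_u$ and $j\ge0$.
\end{lem}

\begin{IEEEproof}
At a place of multiplicity $e\ge1$ in $B$, the derivation $D$ lowers valuations by at most $e+1\le2e$. It does not lower the valuation at $P_\infty$, and it preserves regularity elsewhere. So $D^jf\in L(uP_\infty+2jB)$. The divisor $cP_\infty-2B$ has degree at least $g$, and we take $\eta$ in its Riemann--Roch space.
\end{IEEEproof}

Let $P_1,\dots,P_n$ be rational points outside $B$ and different from $P_\infty$. Then $T=x-x(P_i)$ is a local parameter at $P_i$. For $u<n$, the AG code is the image of $L_u$ under the injective map $\ev(f)=(f(P_1),\dots,f(P_n))$. For $f$ regular at $P_i$, let
\[
	\jet_i(f)=\bigl(f(P_i),Df(P_i),\dots,D^{p-1}f(P_i)\bigr)\in\F^p.
\]
This vector is zero if and only if $f$ vanishes to order at least $p$ at $P_i$.

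We regard $q$ and all parameters other than $n$, $u$ and $g\le n$ as constants. \emph{Bounded} means bounded in terms of these constants, and \emph{efficient} means deterministic and polynomial in $n$. A family of codes is \emph{explicit} if it can be constructed and encoded efficiently. Distributions given to an algorithm have rational values and come from a fixed finite set. The curve is given by a possibly singular plane equation of degree polynomial in $n$. Arithmetic in $K$, local expansions, and Riemann--Roch spaces can then be computed efficiently \cite{Hess}. We write $\log$ for the logarithm to base $2$.

\section{Interpolation Decoding}\label{sec:dec}

Fix an integer $\Lambda\ge2$, and let
\begin{equation}\label{eq:theta}
	d=\lceil3\Lambda\ln\Lambda\rceil,\qquad
	\Theta=u(1+\ln\Lambda)+19(g+1)\Lambda+\frac{6n}{\Lambda}.
\end{equation}
The decoder will perform roughly as a random code over an alphabet of size $\Lambda$ would.

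Let $s\ge1$ satisfy $s(d+1)\le p$. An \emph{$s$-equation} is a nonzero polynomial $Q$ over $K$ in the variables $Y_{k,j}$, where $1\le k\le s$ and $0\le j\le d$, of degree less than $p$ in each variable. Its total degree is less than $p^2$. We write $Q(f_1,\dots,f_s)$ for its value at $Y_{k,j}=D^jf_k$. The decoder uses $s=1$, and the bound on the list size uses larger $s$.

\subsection{Interpolation with Soft Information}

A \emph{pattern} is an element $A$ of $(\F\cup\set{*})^s$. Let $e(A)$ be the number of its entries in $\F$. We say that $A$ \emph{matches} $y\in\F^s$ if $A_k\in\set{y_k,*}$ for all $k$. For each $i$, let $\Pi_i$ be a probability distribution on patterns with $\Pi_i^*=\Pi_i(*,\dots,*)>0$, and let
\[
	\omega_i(y)=\max\set{\Lambda^{e(A)}\Pi_i(A)\mid\text{$A$ matches $y$}}.
\]

\begin{prop}\label{prop:interp}
One can efficiently compute an $s$-equation $Q$ such that $Q(f_1,\dots,f_s)=0$ for all $f_1,\dots,f_s\in L_u$ with
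\begin{equation}\label{eq:score}
	\sum_{i=1}^n\ln\omega_i\bigl(f_1(P_i),\dots,f_s(P_i)\bigr)\ge s\Theta.
\end{equation}
\end{prop}

\begin{IEEEproof}
Let $z=1-1/\Lambda$ and $\lambda=-\ln z$, so that $1/\Lambda\le\lambda\le2/\Lambda$. For a monomial $Y^b$ in the variables $Y_{k,j}$, with $j\ge0$ unrestricted, put
\[
	|b|=\sum b_{k,j},\qquad o(b)=\sum jb_{k,j},\qquad w(b)=|b|+o(b).
\]
We call $w(b)$ the weight. Let $\Omega$ be the set of monomials allowed in an $s$-equation. For an integer $M$, we seek
\[
	Q=\sum_{b\in\Omega}a_bY^b,\qquad a_b\in\eta^{o(b)}L_{M-u|b|-c\,o(b)}.
\]
By Lemma \ref{lem:eta}, $Q(f_1,\dots,f_s)\in L_M$ for all $f_k\in L_u$.

Let $m_{i,A}\ge0$ be the largest integer with
\[
	z^{-m_{i,A}}\le\max\set{1,\Lambda^{e(A)}\Pi_i(A)/\Pi_i^*}.
\]
For each $i$ and $A$, expand the coefficients of $Q$ at $P_i$, and substitute the series $f_k=\sum_jc_{k,j}T^j$. Here $c_{k,0}=A_k$ if $A_k\in\F$, and all other $c_{k,j}$ are indeterminates. We require
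\begin{equation}\label{eq:cond}
	Q(f_1,\dots,f_s)\equiv0\pmod{T^{m_{i,A}}}.
\end{equation}
These conditions are linear in $Q$. The algorithm takes the least $M\ge0$ for which they have a nonzero solution. We now bound this $M$.

For an integer $W$, restrict $Q$ to monomials of weight at most $W$. We compare the numbers of unknowns and conditions on average over $W$. Let
\[
	Z=\prod_{j\ge1}(1-z^j)^{-s},\qquad Z_\Omega=\sum_{b\in\Omega}z^{w(b)},\qquad
	\langle\phi\rangle=\frac{1-z}{Z_\Omega}\sum_{W\in\mathbb{Z}}z^W\phi(W).
\]
Under the distribution $z^{w(b)}/Z$ on all monomials, the exponents $b_{k,j}$ are independent geometric variables of ratio $z^{j+1}$. As $z^p\le z^d\le\Lambda^{-3}$, we have
\[
	\sum_{j>d}z^{j+1}+\sum_{j\ge0}z^{p(j+1)}\le\frac1{\Lambda^2}+\frac1{\Lambda^3-1}\le\frac1\Lambda.
\]
Hence $\beta=Z_\Omega/Z\ge z^s$. Conditioning on $\Omega$ truncates each exponent separately, which does not increase its mean. So under the distribution $z^{w(b)}/Z_\Omega$ on $\Omega$,
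\[
	\E|b|\le\sum_{j\ge1}\frac{s}{e^{\lambda j}-1}\le\frac s\lambda(1+\ln\Lambda),\qquad
	\E\,o(b)\le\int_0^\infty\frac{st\,dt}{e^{\lambda t}-1}=\frac{s\pi^2}{6\lambda^2}\le\frac{2s\Lambda}{\lambda}.
\]
The indicator of $w(b)\le W$ has average $z^{w(b)}/Z_\Omega$. Therefore the average number of unknowns is at least
\begin{equation}\label{eq:unknowns}
	M+1-g-\frac s\lambda\bigl(u(1+\ln\Lambda)+2c\Lambda\bigr).
\end{equation}

At the point $P_i$, we enforce \eqref{eq:cond} in two steps. Let $\nu=\nu_i=s+\lceil\lambda^{-1}\ln(1/\Pi_i^*)\rceil$, so that $z^\nu\le\beta\Pi_i^*$. First, whenever $W-\nu<w(b)\le W$, we require $a_b$ to vanish at $P_i$ to order $w(b)-W+\nu$. The average number of these conditions is
\begin{equation}\label{eq:first}
	(1-z)\sum_{j=0}^{\nu-1}z^j(\nu-j)=\nu-\frac{z(1-z^\nu)}{1-z}.
\end{equation}
Now every term $T^lY^b$ in the expansion of $Q$ has $w(b)-l\le W-\nu$. Give $c_{k,j}$ the weight $j+1$. The substitution replaces $Y_{k,j}$ by a linear combination of the terms $c_{k,j+l}T^l$. So afterwards the coefficient of $T^l$ has weight at most $W-\nu+l$.

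Second, for each $A$ and each $l<m_{i,A}$, we require this coefficient to be zero. The monomials in the indeterminates left free by $A$ have generating function $Z(1-z)^{e(A)}=Z\Lambda^{-e(A)}$. Thus the average number of these conditions is at most
\begin{equation}\label{eq:second}
	\sum_A\frac{\Lambda^{-e(A)}}{\beta}\sum_{l<m_{i,A}}z^{\nu-l}
	=\frac{z}{1-z}\cdot\frac{z^\nu}{\beta}\sum_A\Lambda^{-e(A)}(z^{-m_{i,A}}-1)
	\le\frac{z}{1-z}(1-\Pi_i^*).
\end{equation}
For the inequality, note that the pattern $(*,\dots,*)$ contributes zero to the last sum, and any other pattern at most $\Pi_i(A)/\Pi_i^*$. Since $z^\nu\le\Pi_i^*$, the sum of \eqref{eq:first} and \eqref{eq:second} is at most $\nu_i$.

If \eqref{eq:unknowns} exceeds $\sum_i\nu_i$, then for some $W$ there are more unknowns than conditions. Hence
\[
	M\le g+\frac s\lambda\bigl(u(1+\ln\Lambda)+2c\Lambda\bigr)+\sum_i\nu_i=O(n),
\]
and the computation is efficient.

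Finally suppose \eqref{eq:score} holds, and let $A_i$ be a pattern attaining $\omega_i$. Then $Q(f_1,\dots,f_s)$ has at least $\sum_im_{i,A_i}$ zeros, and $m_{i,A_i}>\lambda^{-1}\ln(\omega_i/\Pi_i^*)-1$. So
\[
	\lambda\Bigl(\sum_im_{i,A_i}-M\Bigr)>s\Theta-s\bigl(u(1+\ln\Lambda)+2c\Lambda\bigr)-\lambda g-\lambda n(s+2)\ge0.
\]
A function in $L_M$ with more than $M$ zeros is zero.
\end{IEEEproof}

\subsection{Local Expansions of Solutions}

In characteristic $p$, an equation may have exponentially many solutions in $L_u$; already $Df=0$ holds for every $p$th power. But the solutions have few jets. The passage to partial derivatives in the next proof follows Kopparty \cite{Kop}.

\begin{prop}\label{prop:jets}
Let $Q$ be an $s$-equation, $1\le r\le p$, and $1\le i\le n$. One can efficiently compute a set $J\subset(\F^p)^r$ with
\[
	\log_q|J|\le7(s-1)p+9rs(d+1)
\]
that has the following property. If $\calS\subset L_u$ and $Q$ vanishes on $\calS^s$, then $(\jet_i(f_1),\dots,\jet_i(f_r))\in J$ for all $f_1,\dots,f_r\in\calS$.
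\end{prop}

\begin{IEEEproof}
Order the variables $Y_{k,j}$ lexicographically. Consider all pairs $(G,Y)$, where $Y$ is a variable and $G$ is obtained from an iterated partial derivative of $Q$ by setting the variables after $Y$ to zero. Derivatives of order $p$ in one variable vanish, so we need at most $s(d+1)p^{s(d+1)}\le q^{2s(d+1)}$ pairs.

Let $\calS$ be nonempty and as in the statement. Let $k\le s$ be the largest integer such that, for some $\mathbf{h}\in\calS^{k-1}$, the polynomial $Q(\mathbf{h},\cdot)$ in the remaining variables is nonzero. Then $Q(\mathbf{h},f,\cdot)=0$ for every $f\in\calS$. Taking the coefficient of a suitable monomial in the variables after $Y_{k,d}$, we get a nonzero polynomial $Q_1$ in $Y_{k,0},\dots,Y_{k,d}$ that vanishes on $\calS$. Let $Q_{l+1}$ be the derivative of $Q_l$ with respect to the last variable occurring in it. All exponents are less than $p$, so these polynomials are nonzero, and the sequence ends in a nonzero element of $K$. Thus every $f\in\calS$ satisfies $Q_l(f)=0$ and $Q_{l+1}(f)\ne0$ for some $l$. It follows that for one of our pairs $(G,Y_{k,j})$,
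\begin{equation}\label{eq:simple}
	G(\mathbf{h},f)=0,\qquad S(\mathbf{h},f)\ne0,\qquad\text{where }S=\partial G/\partial Y_{k,j}.
\end{equation}

We express the derivatives of $f$ in the polynomial ring over $K$ in $Y_{k,0},\dots,Y_{k,j}$ and in the $Y_{k',l}$ with $k'<k$ and $l<p$. Extend $D$ to a derivation $D_0$ of this ring that sends $Y_{k,j}$ and each $Y_{k',p-1}$ to zero, and raises the second index of every other variable by one. Let
\[
	\vartheta=SD_0-(D_0G)\,\partial/\partial Y_{k,j}.
\]
Differentiating $G(\mathbf{h},f)=0$ gives $D^{j+1}f=-(D_0G/S)(\mathbf{h},f)$. Hence $D(\Phi(\mathbf{h},f))=(\vartheta\Phi/S)(\mathbf{h},f)$ for every polynomial $\Phi$. By induction,
\[
	D^lf=\frac{N_l}{S^{2l}}(\mathbf{h},f),\qquad N_0=Y_{k,0},\qquad N_{l+1}=S\,\vartheta N_l-2lN_l\,\vartheta S.
\]
For $l<p$, both $N_l$ and $S^{2l}$ have degree at most $2p^3$.

Now fix $r$ pairs with the same $k$ and with nonzero $S$, one pair for each of $f_1,\dots,f_r$. Use common variables for $\mathbf{h}$ and separate variables for each $f_\mu$. There are at most $m=(s-1)p+r(d+1)$ variables in all. Let $\mathcal{P}$ be the $K$-space of polynomials in $rp$ variables of degree less than $q$ in each. Substitute for these variables the $rp$ fractions $N_l/S^{2l}$, and multiply by the $(q-1)$th powers of all the denominators. This maps $\mathcal{P}$ linearly to polynomials in at most $m$ variables, of degree at most $2rp^4(q-1)<q^7$. Its kernel $I$ therefore has codimension at most $q^{7m}$. Every element of $I$ vanishes at $(D^lf_\mu)_{\mu,l}$ whenever each $f_\mu$ satisfies \eqref{eq:simple} for its pair.

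The elements of $I$ whose coefficients are regular at $P_i$ form a saturated module over the local ring at $P_i$. Their reductions thus form an $\F$-space of dimension $\dim_KI$. Polynomials over $\F$ of degree less than $q$ in each variable are the same as functions on $\F^{rp}$. So the reductions have at most $q^{7m}$ common zeros, and the jets of $f_1,\dots,f_r$ form one of them.

Let $J$ be the union of these zero sets over the at most $q^{2rs(d+1)}$ choices of pairs. It does not depend on $\calS$ and has the stated size. Gaussian elimination with pivots of least valuation computes it in a bounded number of operations in $K$.
\end{IEEEproof}

\subsection{Choice of the Subcode}

We constrain the jets by an expander code. Part (i) below is the list recovery argument of Hemenway and Wootters \cite{HW}. Part (ii) is related to the evasive subspaces of \cite{GRZ} and to the expander-based subspace designs of \cite{GGH}.

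\begin{lem}\label{lem:tanner}
Let $4\le\kappa\le p$ and $r\ge1$ be integers, let $\gamma=\kappa/p$, and suppose $8r\le\gamma p$. There is a constant $\Delta$ with the following property. Let $n'=\Delta N$ with $N$ a square, and let $J_1,\dots,J_{n'}\subset(\F^p)^r$ have size at most $q^{\kappa r/2}$. One can efficiently construct a subspace $\calT\subset(\F^p)^{n'}$ of codimension at most $2\kappa n'$ such that:
\begin{enumerate}
\item[(i)] For any sets $S_e\subset\F^p$ of size at most $q^{\kappa/2}$, the set $\calT\cap\prod_eS_e$ has bounded size and can be found efficiently.
\item[(ii)] If $\calS\subset\calT$, and for every $e$ the $e$th blocks of any $r$ elements of $\calS$ form a tuple in $J_e$, then $\calS$ spans a space of dimension less than $8r/\gamma$.
\end{enumerate}
\end{lem}

\begin{IEEEproof}
Take a $\Delta$-regular bipartite multigraph with $N$ vertices on each side and normalized second singular value at most $\zeta$, a small constant specified below. Double covers of powers of the Margulis graphs will do \cite{HLW}. Between vertex sets of densities $a$ and $b$, the fraction of edges is within $\zeta\sqrt{ab}$ of $ab$. Consider a nonempty edge set that has degree at least $\theta\Delta$ at every vertex it touches, where $\theta\ge2\zeta$. Its density lies between $\theta\sqrt{ab}$ and $ab+\zeta\sqrt{ab}$. So $\sqrt{ab}\ge\theta/2$, and
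\begin{equation}\label{eq:dense}
	\text{the set has at least $\theta^2n'/2$ edges.}
\end{equation}

Index the blocks by the edges. For a subspace $W$, let $r_e(W)$ and $r_v(W)$ be the dimensions of its projections to the edge $e$ and to the edges at the vertex $v$. Put $\ell=\lfloor q^{\kappa/2}\rfloor$. At each vertex $v$, we choose a code $\calT_v\subset(\F^p)^\Delta$, defined by $\kappa\Delta$ linear equations, such that:
\begin{enumerate}
\item[(a)] no product of sets of size at most $\ell$ contains $4p\ell$ independent words of $\calT_v$;
\item[(b)] $\sum_{e\ni v}r_e(W)>\gamma w\Delta/4$ for every subspace $W\subset\calT_v$ of dimension $1\le w\le p$;
\item[(c)] no $r$ independent words of $\calT_v$ have their $e$th blocks in $J_e$ for all $e\ni v$.
\end{enumerate}
Random equations are satisfied by $w$ given independent words with probability $q^{-\kappa\Delta w}$. As in \cite{ZP}, (a) therefore fails with probability at most $q^{p\ell\Delta}(\ell q^{-\kappa})^{4p\ell\Delta}\le q^{-\Delta}$. Likewise (c) fails with probability at most $q^{-\kappa r\Delta/2}$. There are at most $q^{2pj}$ matrices of size $w\times p$ and rank $j$. So (b) fails with probability at most $\sum_w(w+1)^\Delta q^{-\kappa w\Delta/2}\le\sum_wq^{-w\Delta}$. For $\Delta\ge8$ these add up to less than one, and $\calT_v$ is found by a bounded search.

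Let $\calT$ consist of the words whose projection at every $v$ lies in $\calT_v$. By (b) with $w=1$ and \eqref{eq:dense}, a nonzero word of $\calT$ has at least $\sigma n'$ nonzero blocks, where $\sigma=\gamma^2/32$. Let $C=q^{4p\ell}$ and $\theta=\sigma/(4C^C)$. We take $\zeta\le\min\set{\theta/2,\gamma\sigma/(8pq^{p^2})}$, a bound that does not depend on $\Delta$.

We prove (i). By (a), at most $C$ words of $\calT_v$ are consistent with the sets $S_e$. Each edge at $v$ partitions these words according to their block on that edge. Put two edges at $v$ in the same class if they give the same partition. There are at most $C^C$ classes at $v$, and the block on one edge of a class determines the blocks on the others. As long as some nonempty class has fewer than $\theta\Delta$ remaining edges, delete those edges. Each class is deleted at most once, so at most $2NC^C\theta\Delta=\sigma n'/2$ edges are lost. Join two remaining edges if they share a class. By \eqref{eq:dense}, there are at most $2/\theta^2$ connected components. Guess the block on one edge in each component. This determines all remaining blocks, and these determine at most one word of $\calT$, which is found by linear algebra.

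We prove (ii). For a subspace $W\subset\calT$, let $\mu(W)$ and $\mu'(W)$ be the averages of $r_v(W)$ over the left and the right vertices. We claim that
\begin{equation}\label{eq:mu}
	\mu(W)\ge\tfrac\gamma8\dim W\qquad\text{if }\dim W\le p.
\end{equation}
Suppose $W\ne0$, so that $\mu'(W)\ge\sigma$. Let $W_v\subset W$ be the kernel of the projection at $v$. For a left vertex $v'$ and a right vertex $v$, put
\[
	\phi(v',v)=\dim W/(W_{v'}+W_v)=r_{v'}(W)-r_{v'}(W_v).
\]
For an edge $e=v'v$, we have $\phi(v',v)\ge r_e(W)$. By (b), the average of $\phi$ over the edges is then at least $\gamma\mu'(W)/4$. The spaces $W_v$ take at most $q^{p^2}$ values, and $0\le\phi\le p$. So the average of $\phi$ over all pairs differs from that over the edges by at most $pq^{p^2}\zeta$, and is at least $\gamma\mu'(W)/8$. That is,
\[
	\sum_{\text{right }v}\Bigl(\mu(W)-\mu(W_v)-\tfrac\gamma8r_v(W)\Bigr)\ge0.
\]
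The terms with $r_v(W)=0$ vanish, so some term with $r_v(W)>0$ is nonnegative. As $\dim W_v=\dim W-r_v(W)$, the claim follows by induction.

If $W$ lies in the span of $\calS$, then $\mu(W)<r$ by (c). By \eqref{eq:mu}, the span has no subspace of dimension $\lceil8r/\gamma\rceil\le p$.
\end{IEEEproof}

To pass from the dimension of a list to its size, we use a subspace evasive set, as proposed in \cite{GW}. Explicit sets are constructed in \cite{DL,BCC}. For bounded dimension, a standard count on a generic variety suffices.

\begin{lem}\label{lem:evasive}
Let $t>2w\ge2$ be fixed integers and let $k$ be large. There is a set $E\subset\F^k$ with $\log_q|E|\ge(1-2w/t)(k-t)$ that meets every subspace of dimension at most $w$ in at most $t$ points. Encoding into $E$ and testing membership are efficient.
\end{lem}

\begin{IEEEproof}
Over the algebraic closure of $\F$, let $\Gamma$ be the affine space of polynomial maps $\mathbb{A}^{t-2w}\to\mathbb{A}^{2w}$ of degree at most $t$. Call a map bad if its graph contains $t+1$ distinct points that span a space of dimension at most $w$. Tuples of $t+1$ points of $\mathbb{A}^t$ with such a span form a variety of dimension at most $w(2t+1)$. Polynomials of degree at most $t$ interpolate any values at $t+1$ distinct points. So the maps whose graph contains a given tuple of distinct points form an empty set or a set of codimension $2w(t+1)$. Hence the bad maps form a constructible set of codimension at least $w$ in $\Gamma$. Elimination gives a nonzero polynomial over $\F$ that vanishes on this set and does not depend on $k$.

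Construct the extension $\F'$ of $\F$ of degree $\lfloor k/t\rfloor$ \cite{Sho}. A search in a grid of bounded size finds a map over $\F'$ at which the polynomial is nonzero. Let $E$ be its graph in $(\F')^t$, embedded $\F$-linearly in $\F^k$. The $\F'$-span of an $\F$-space of dimension at most $w$ has dimension at most $w$, and the assertion follows.
\end{IEEEproof}

\subsection{Decoding Algorithm}\label{sec:alg}

Let $\Sigma$ be a finite set of received symbols. For each $a\in\Sigma$, let $\pi_a$ be a probability distribution on $\F\cup\set{*}$ with $\pi_a(*)>0$. For a received vector $v\in\Sigma^n$ and $\tau\ge0$, let
\[
	\calL(v,\tau)=\Bigl\{f\in L_u\Bigm|\sum_{i=1}^n\ln\max\bigl\{\pi_{v_i}(*),\Lambda\pi_{v_i}(f(P_i))\bigr\}\ge\Theta+\tau n\Bigr\}.
\]
Fix positive integers $s$ and $\kappa$ such that, with $\gamma=\kappa/p$,
\begin{equation}\label{eq:hyp}
	36s(d+1)\le\kappa\le p/7,\qquad232s\le\gamma^2p.
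\end{equation}
Let $r=\lceil28s/\gamma\rceil$, $w=\lceil8r/\gamma\rceil$, and $t=\lceil2w/\gamma\rceil$. We assume that $u$ is large in terms of the constants. Then we can choose $n'=\Delta N$, with $N$ a square, such that $u/p<n'\le2u/p$.

\paragraph{Initialization} This step is done once and defines the code. Apply Proposition \ref{prop:interp} with
\[
	\Pi_i(A)=\frac1{|\Sigma|}\sum_{a\in\Sigma}\prod_{k=1}^s\pi_a(A_k)
\]
to get an $s$-equation $Q_0$. Apply Proposition \ref{prop:jets} to $Q_0$ to get sets $J_i$ for $1\le i\le n'$, and construct $\calT$ by Lemma \ref{lem:tanner}. Let
\[
	V=\set{f\in L_u\mid(\jet_1(f),\dots,\jet_{n'}(f))\in\calT},
\]
and let $E\subset V$ be given by Lemma \ref{lem:evasive}.

\paragraph{Interpolation} On receiving $v$, apply Proposition \ref{prop:interp} with one unknown function and $\Pi_i=\pi_{v_i}$ to get a $1$-equation $Q$.

\paragraph{Elimination} Apply Proposition \ref{prop:jets} to $Q$, with $1$ in place of $s$ and $r$, to get sets $S_i\subset\F^p$ for $1\le i\le n'$.

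\paragraph{Termination} Compute $\calT\cap\prod_iS_i$, and output the functions in $V$ that have these jets.

\subsection{Proof of the Algorithm}

\begin{thm}\label{thm:main}
Assume \eqref{eq:hyp}. All the steps above are efficient, and the following hold for every $v\in\Sigma^n$.
\begin{enumerate}
\item[(a)] We have $\dim V\ge(1-4\gamma)u-g$. The output has bounded size and contains $V\cap\calL(v,0)$.
\item[(b)] We have $\log_q|E|\ge(1-6\gamma)u-g$. If $\tau\ge(\ln|\Sigma|)/s$, then $|E\cap\calL(v,\tau)|\le467s/\gamma^3$.
\end{enumerate}
\end{thm}

\begin{IEEEproof}
By the choice of $r$ and \eqref{eq:hyp}, both $7sp$ and $9rs(d+1)$ are at most $\kappa r/4$. So $|J_i|\le q^{\kappa r/2}$, and similarly $|S_i|\le q^{\kappa/4}$. Also $8r\le232s/\gamma\le\gamma p$. Thus Lemma \ref{lem:tanner} applies. Since $pn'>u$, a function in $L_u$ is determined by its first $n'$ jets. The codimension of $V$ in $L_u$ is at most $2\kappa n'\le4\gamma u$. Every $f\in\calL(v,0)$ satisfies $Q(f)=0$, so its jets lie in the sets $S_i$. This proves (a).

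The size of $E$ follows from Lemma \ref{lem:evasive}, as $t\le\gamma u$ for large $u$. Let $f_1,\dots,f_s\in\calL(v,\tau)$. In \textit{Initialization}, we have $\Pi_i(A)\ge|\Sigma|^{-1}\prod_k\pi_{v_i}(A_k)$. Choosing each $A_k$ from $\set{*,f_k(P_i)}$ in the better way, we see that the left side of \eqref{eq:score} is at least $s(\Theta+\tau n)-n\ln|\Sigma|\ge s\Theta$. So $Q_0$ vanishes on $\calL(v,\tau)^s$. By Proposition \ref{prop:jets} and Lemma \ref{lem:tanner}(ii), the set $V\cap\calL(v,\tau)$ spans a space of dimension at most $w$. It therefore contains at most $t\le467s/\gamma^3$ elements of $E$.
\end{IEEEproof}

\section{Garcia--Stichtenoth Codes}\label{sec:gs}

Let $p\ge13$ be prime, $e\in\set{1,2}$, $\ell=p^e$, and $q=\ell^2$. The tower of \cite{GaS} consists of the fields $K_j=\F(x_1,\dots,x_j)$ with
\[
	x_{j+1}^\ell+x_{j+1}=\frac{x_j^\ell}{x_j^{\ell-1}+1}.
\]
The genus of $K_j$ is less than $\ell^j$. The pole of $x_1$ is totally ramified, and $x_j$ has a simple pole above it. There are $(\ell-1)\ell^j$ further rational places, lying over completely split places of $K_1$.

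For $e=2$, we also use the subfield of index $p$ in $K_j$ generated over $K_{j-1}$ by $x_j^p-a^{p-1}x_j$, where $a\ne0$ and $a^\ell+a=0$. By the Hurwitz formula, its genus is at most $\ell^j/p$. Each of these fields is generated by $x_1$ and its last generator, because the latter has a simple pole at a totally ramified place. A plane equation is found efficiently by linear algebra on their expansions at a split place.

So for every $m\ge2$ we have a curve of genus at most $p^m$ with at least $(p^e-6)p^m$ rational points outside $B$ and $P_\infty$. For $e=1$, we take $n=(p-6)p^m$. For $e=2$, we take any large $n$ and the least $m$ that provides $n$ points. In both cases,
\begin{equation}\label{eq:genus}
	g+1\le3n/p.
\end{equation}

In the next theorem, the $\pi_i$ may have total mass less than one.

\begin{thm}\label{thm:entropy}
Let $0<\eps<1$, let $p$ be a prime that is large in terms of $\eps$, and let $q=p^{2e}$ with $e\in\set{1,2}$. For every $\alpha>0$, there are explicit linear codes over $\F_q$ of rate at least $1-2e\alpha-\eps$ with the following property. Given distributions $\pi_1,\dots,\pi_n$ on $\F_q$, one can efficiently find a list of bounded size that contains every codeword $c$ with
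\[
	\sum_{i=1}^n\min\Bigl\{\frac1{2e},\log_q\frac1{\pi_i(c_i)}\Bigr\}\le\alpha n.
\]
The codes exist for infinitely many $n$ if $e=1$, and for all large $n$ if $e=2$.
\end{thm}

\begin{IEEEproof}
We may assume that the stated rate is positive. Take
\[
	\Lambda=\lfloor p/\ln^2p\rfloor,\qquad s=1,\qquad\kappa=\lfloor\eps p/16\rfloor,\qquad u=\lfloor(1-2e\alpha-\eps/2)n\rfloor.
\]
Since $d=O(p/\ln p)$, condition \eqref{eq:hyp} holds for large $p$. By \eqref{eq:genus}, we have $\Theta\le u\ln\Lambda+2n$, and $\ev(V)$ has the stated rate.

Halve each $\pi_i$ and put the remaining mass on $*$. For a codeword $c$ as in the statement, the sum defining $\calL(v,0)$ is at least
\[
	\sum_i\Bigl(\ln\Lambda-\ln2-\min\Bigl\{\ln\Lambda,\ln\frac1{\pi_i(c_i)}\Bigr\}\Bigr)\ge n(\ln\Lambda-1-2e\alpha\ln p).
\]
This is at least $\Theta$, because $(2e\alpha+\eps/2)\ln\Lambda\ge2e\alpha\ln p+3$ for large $p$. Now apply Theorem \ref{thm:main}(a).
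\end{IEEEproof}

For example, label the elements of $\F_{p^2}$ by binary strings of length $m=\lceil2\log p\rceil$. Let $\pi_i(y)=\rho^j(1-\rho)^{m-j}$, where $j$ is the Hamming distance from the label of $y$ to the $i$th received block. Letting $p$ grow, we obtain explicit binary codes that are efficiently list decodable from a fraction $\rho<1/2$ of errors at any rate below $1-2H_2(\rho)$. Here $H_2$ is the binary entropy function, and the capacity is $1-H_2(\rho)$.

\begin{thm}\label{thm:noise}
Let $0<\theta\le1$, and let $\eps>0$ be rational and small in terms of $\theta$. There is an infinite explicit family of codes of rate at least $\theta\eps/6$, over an alphabet of size at most $4\eps^{-4-4\theta}$, that is efficiently list decodable from a fraction $1-\eps$ of errors with lists of size $O(1/(\theta\eps))$. The implied constant is absolute.
\end{thm}

\begin{IEEEproof}
Choose a prime $p$ between $\eps^{-2-2\theta}$ and $2\eps^{-2-2\theta}$, and let $q=p^2$. Write $l=\ln(1/\eps)$, and take
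\[
	\Lambda=\lceil\eps^{-1-\theta}\rceil,\qquad s=\Bigl\lceil\frac{27}{\theta\eps}\Bigr\rceil,\qquad\kappa=\lfloor p/20\rfloor,\qquad u=\lfloor\theta\eps n/4\rfloor.
\]
Then $s(d+1)=O(\eps^{-2-\theta}l/\theta)=o(p)$, so \eqref{eq:hyp} holds. The code is $\ev(E)$. By Theorem \ref{thm:main}(b) and \eqref{eq:genus}, its rate is at least $0.7u/n-3/p\ge\theta\eps/6$.

Let $\Sigma=\F$, $\pi_a(a)=\eps$, and $\pi_a(*)=1-\eps$. If $\ev(f)$ agrees with $v$ in at least $\eps n$ places, then the sum defining $\calL(v,\tau)$ is at least
\[
	n\bigl(\eps\ln(\Lambda\eps)+(1-\eps)\ln(1-\eps)\bigr)\ge n\eps(\theta l-1).
\]
On the other hand, \eqref{eq:theta} and \eqref{eq:genus} give $\Theta/n\le\theta\eps l/2+O(\eps)$. So $f\in\calL(v,\tau)$ with $\tau=\theta\eps l/3$. As $\ln q\le9l\le s\tau$, Theorem \ref{thm:main}(b) bounds the number of such $f\in E$ by $O(s)$. They are among the output of the decoder, and we discard the other functions.
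\end{IEEEproof}

The Singleton bound limits the rate to $\eps+o(1)$. A received vector can be pieced together from any $\lfloor1/(2\eps)\rfloor$ codewords, and the alphabet must have more than $1/\eps$ symbols. Thus, for fixed $\theta$, the rate, the list size, and the number of bits per symbol are all optimal up to constant factors.

\section{Insertions and Deletions}\label{sec:edit}

This section uses only Theorem \ref{thm:entropy}, in the following form, and its notation is independent of the earlier sections.

\begin{lem}\label{lem:sketch}
Let $\alpha>0$ and let $\ell$ be large in terms of $\alpha$. For all large $n$, there is an efficiently computable \emph{sketch} of at most $6\alpha\ell n$ bits for sequences $(c_1,\dots,c_n)$ of $\ell$-bit strings, with the following property. Given a sketch and distributions $\pi_j$ of mass at most one, one can efficiently find a list of bounded size that contains every sequence with this sketch whose \emph{cost}
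\[
	\sum_j\min\set{\ell,\log(1/\pi_j(c_j))}
\]
is at most $\alpha\ell n$.
\end{lem}

\begin{IEEEproof}
If $\alpha\ge1/6$, the sequence is its own sketch. Otherwise choose a prime $p$ with $2^\ell\le p^4\le2^{\ell+4}$, and regard the strings as elements of $\F_{p^4}$. The sketch is the syndrome for the code of Theorem \ref{thm:entropy} with $e=2$ and $\eps=\alpha$. To decode, translate the distributions by any vector with that syndrome.
\end{IEEEproof}

Let $\ed$ denote the edit distance, counting insertions and deletions. Cut a string $\bx$ of length $N=nb$ into blocks $\bx_1,\dots,\bx_n$ of constant length $b$, and suppose $\ed(\bx,\by)\le\delta N$. If we knew roughly where each block lies in $\by$, then Lemma \ref{lem:sketch} would recover $\bx$ from $O(\delta\log(1/\delta))N$ bits. We locate the blocks in stages, by a monotone matching of hash values as in \cite{HS,CJLW}. Our hash survives a density $\rho$ of edits and has only $O(\rho^{1.1})b$ bits. This makes the costs of the stages decrease geometrically.

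Let $\delta$ be small. Put $a_0=\lceil\delta^{-1/5}\rceil$ and $a_i=\lceil a_{i-1}^{10/11}\rceil$, and let $m$ be the last index with $a_m\ge578$. Let $\rho_i=a_i^{-5}$. Then
\begin{equation}\label{eq:rho}
	\rho_0\le\delta,\qquad\rho_m=\Omega(1),\qquad\sum_{i=0}^m\log(1/\rho_i)=O(\log(1/\delta)),
\end{equation}
with absolute constants. Let $b$ be a multiple of every $a_i^6$, and large in terms of $\delta$.

For $\bz\in\set{0,1}^b$, let $H_i(\bz)$ be the vector of Hamming weights of its consecutive pieces of length $a_i^6$. A string $\bw$ \emph{$k$-fits} a vector $H$ if $\ed(\bw,\bz)\le k$ for some $\bz$ with $H_i(\bz)=H$. A \emph{$k$-matching} of $\bx$ into $\by$ at stage $i$ is a sequence of pairs $(j,I)$ such that $\by[I]$ $k$-fits $H_i(\bx_j)$, the indices $j$ increase, and the intervals $I$ are disjoint and increase. We call $\bx$ \emph{good} if, for every $1\le i\le m$, each $2\rho_ib$-matching of $\bx$ into itself has at most $\delta n$ pairs in which $I$ is disjoint from the $j$th block. Largest matchings are found, and goodness is tested, by dynamic programming.

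\begin{lem}\label{lem:good}
For large $N$, one can efficiently construct a set of $N^{O_\delta(1)}$ masks in $\set{0,1}^N$ such that every string becomes good when a suitable mask is added to it modulo $2$.
\end{lem}

\begin{IEEEproof}
Fix a stage, and write $a=a_i$, $\rho=\rho_i$, and $t=b/a^6$, so that $\rho b=at$. Fix a string $\bw$. If $\ed(\bw,\bz)\le2at$, then $\bw$ splits into $t$ pieces whose distances to the pieces of $\bz$ add up to at most $2at$. The differences in length and in weight between corresponding pieces determine $H_i(\bz)$. They are $2t$ integers whose absolute values add up to at most $4at$. So $\bw$ $2\rho b$-fits at most
\[
	2^{2t}\binom{4at+2t}{2t}\le(17a)^{2t}
\]
vectors. For uniform $\bz$, each value of $H_i(\bz)$ has probability at most $a^{-3t}$. Hence $\bw$ $2\rho b$-fits $H_i(\bz)$ with probability at most $(289/a)^t\le2^{-t}$.

Suppose more than $\delta n$ pairs violate goodness. Cut them into runs of $r=\lceil\log N\rceil$ consecutive pairs. There are at least $\delta n/(2r)$ runs, so in one of them the blocks and the intervals each span at most $4rb/\delta$ positions. Choosing the two windows, the blocks, and the endpoints of the intervals, we count at most $N^2(11b/\delta)^{3r}$ possible such runs.

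The intervals have lengths between $b/2$ and $2b$. Thus a pair involves at most four blocks, and a block is involved in at most four pairs. So each run contains $r/16$ pairs that involve disjoint sets of blocks. For uniform $\bx$, a given run is then a matching with probability at most $2^{-tr/16}$. Since $b$ is large, the sum of these probabilities over all runs is at most $N^216^{-r}\le N^{-2}$.

Each of these $N^{O_\delta(1)}$ events depends on at most $3rb=O_\delta(\log N)$ bits. Take the masks from a sample space whose bias is a sufficiently small power of $1/N$ \cite{NN}. Adding a fixed string preserves the bias, so the sum over all runs and stages remains less than one.
\end{IEEEproof}

\begin{lem}\label{lem:locate}
Let $\bx$ be good and $\ed(\bx,\by)\le\delta N$. Let an optimal alignment split $\by$ into $\by_1,\dots,\by_n$, and put $k_j=\ed(\bx_j,\by_j)$, so that $\sum_jk_j\le\delta N$. From $\by$ and the vectors $H_i(\bx_j)$, one can efficiently compute sets $\calY_j$ of at most $15b^2$ strings of length at most $2b$ such that
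\begin{equation}\label{eq:located}
	\by_j\in\calY_j\quad\text{and}\quad k_j\le\rho_ib
\end{equation}
for all but $4\delta n/\rho_i$ indices $j$.
\end{lem}

\begin{IEEEproof}
Write $\rho=\rho_i$. Compute a largest $\rho b$-matching of $\bx$ into $\by$. If $(j,I)$ is one of its pairs, let $\calY_j$ consist of the substrings of $\by$ of length at most $2b$ that overlap or abut $I$. For other $j$, let $\calY_j$ be empty.

At most $\delta n/\rho$ indices have $k_j>\rho b$. The others form a matching with their $\by_j$, so at most $\delta n/\rho$ indices are unmatched. The alignment carries the matched intervals $I$ to disjoint increasing intervals $I'$ of $\bx$, with $\sum\ed(\bx[I'],\by[I])\le\delta N$. Thus for all but $\delta n/\rho$ pairs, $\bx[I']$ $2\rho b$-fits $H_i(\bx_j)$. As $\bx$ is good, $I'$ meets the $j$th block for all but $\delta n$ of these pairs. When it does, the parts of the alignment for $I$ and for $\by_j$ share a step, so $\by_j$ overlaps or abuts $I$. Adding the four numbers of exceptions gives the result.
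\end{IEEEproof}

\begin{prop}\label{prop:editlist}
There is an efficiently computable sketch of $O(\delta\log(1/\delta))N$ bits with the following property. Given a sketch and $\by$, one can efficiently find a list of bounded size that contains every good $\bx$ with this sketch and $\ed(\bx,\by)\le\delta N$.
\end{prop}

\begin{IEEEproof}
The sketch consists of $2m+1$ sketches from Lemma \ref{lem:sketch}. In each of them, both $\ell$ and the allowed cost per block are fixed multiples of $b$, so the lemma applies for large $b$. The decoder follows every element of every list that it obtains. There are boundedly many branches, and we analyze the correct one.

After stage $i$, the decoder holds sets $\calX_j$ of size at most $15b^2$ such that
\begin{equation}\label{eq:inv}
	\bx_j\in\calX_j\quad\text{for all but $4\delta n/\rho_i$ indices $j$.}
\end{equation}
For $i=0$, empty sets will do, since $\rho_0\le\delta$. Let $1\le i\le m$, and write $\rho=\rho_i$ and $\theta=\rho_{i-1}$.

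We first recover the vectors $H_i(\bx_j)$. Each is written with
\[
	\ell=\frac{b\lceil\log(a_i^6+1)\rceil}{a_i^6}\le7ba_i^{-11/2}\le7\theta b
\]
bits. Let $\pi_j$ be the distribution of $H_i(\bz)$ for uniform $\bz\in\calX_j$; an empty set gives mass zero. By \eqref{eq:inv}, the cost is at most $n\log(15b^2)+4\delta n\ell/\theta=O(\delta N)$. Having these vectors, we compute the sets $\calY_j$ of Lemma \ref{lem:locate}.

For a string $\bw$ of length at most $2b$ and $0<\xi\le1/4$, summing over the possible deletions and insertions gives
\begin{equation}\label{eq:ball}
	\sum_{\bz}\xi^{\ed(\bw,\bz)}\le(1+\xi)^{2b}(1-2\xi)^{-2b-1}\le2^{21\xi b}.
\end{equation}
With $\xi=\rho$, this shows that a ball of radius $2\rho b$ in $\set{0,1}^b$ has at most $2^{\ell'}$ elements, where $\ell'=\rho b(21+2\lceil\log(1/\rho)\rceil)$. Greedy coloring gives a map $\chi:\set{0,1}^b\to\set{0,1}^{\ell'}$ that separates any two distinct strings within distance $2\rho b$.

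We next recover the colors $\chi(\bx_j)$. Let $\pi_j$ be the distribution of $\chi(\bz)$ for the following choice of $\bz\in\set{0,1}^b$. With probability $1/2$, take $\bz$ uniform in $\calX_j$. With probability $1/2$, take $\bw$ uniform in $\calY_j$, and give $\bz$ the mass $2^{-21\theta b}\theta^{\ed(\bw,\bz)}$, which \eqref{eq:ball} permits. An index with $\bx_j\in\calX_j$ costs at most $\log(30b^2)$. There are at most $4\delta n/\theta$ other indices. Those among them that satisfy \eqref{eq:located} cost at most $\log(30b^2)+21\theta b+k_j\log(1/\theta)$. The remaining indices number at most $4\delta n/\rho$ and cost at most $\ell'$ each. The total is at most
\[
	n\log(30b^2)+84\delta N+\delta N\log\frac1\theta+\frac{4\delta n\ell'}{\rho}=O\Bigl(\delta N\log\frac1{\rho_{i-1}}\Bigr).
\]
Let the new set $\calX_j$ consist of the strings of color $\chi(\bx_j)$ within distance $\rho b$ of some $\bw\in\calY_j$. There is at most one such string for each $\bw$, and \eqref{eq:inv} follows from \eqref{eq:located}.

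After stage $m$, we recover the blocks $\bx_j$ themselves, using the uniform distributions on the sets $\calX_j$. The cost is at most $n\log(15b^2)+4\delta N/\rho_m=O(\delta N)$. Each sketch is at most six times as long as the allowed cost, so \eqref{eq:rho} gives the stated total length.
\end{IEEEproof}

The last step has the encoder run the list decoder, in the manner of syndrome compression \cite{SGB}.

\begin{thm}\label{thm:edit}
There is an absolute constant $C$ such that, for every fixed $0<\delta<1/2$ and all large message lengths, there are explicit binary codes of rate at least $1-C\delta\log(1/\delta)$ that are uniquely decodable from a fraction $\delta$ of insertions and deletions in deterministic polynomial time.
\end{thm}

\begin{IEEEproof}
Taking $C$ large, we may assume that $\delta$ is small. Pad the message to a length $N$ divisible by $b$, and add a mask from Lemma \ref{lem:good} to get a good string $\bx$. Compute its sketch, and run Proposition \ref{prop:editlist} with $\by=\bx$. For each other string in the list, record a position where it differs from $\bx$, and the bit of $\bx$ there. These records and the index of the mask take $O_\delta(\log N)$ bits.

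Schulman and Zuckerman \cite{SZ} give explicit binary codes of constant rate that efficiently correct a constant fraction of insertions and deletions. Encode the sketch, the index, and the records by such a code, padded so that it corrects $\delta N$ edits. Append the result to $\bx$. The codeword has length $(1+O(\delta\log(1/\delta)))N\le2N$.

Suppose at most $\delta N/4$ edits occur. Let $\by$ be the first $N$ received bits. Then $\ed(\bx,\by)\le\delta N/2$, and the remaining bits are within distance $\delta N/2$ of the appended part, which we therefore recover. Apply Proposition \ref{prop:editlist} to $\by$. Keep the strings that are good, have the given sketch, lie within distance $\delta N/2$ of $\by$, and agree with the records. The string $\bx$ is kept. Any other such string is within distance $\delta N$ of $\bx$, so it was in the encoder's list and contradicts a record. Hence we recover $\bx$ and the message.

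The code thus corrects a fraction $\delta/8$ of edits. Replacing $\delta$ by $8\delta$ completes the proof.
\end{IEEEproof}

\section{Final Remarks}\label{sec:final}

We have given an interpolation decoder whose redundancy is a constant multiple of the total uncertainty in the received vector. It yields explicit codes of optimal order for insertions and deletions, and for list decoding under high noise.

The results are asymptotic. The constants in the running times are enormous, and the exponent in Theorem \ref{thm:edit} depends on $\delta$ through the search for a mask. That theorem does not cover $\delta$ tending to zero with the length. We decode subcodes with a small loss of rate, and make no claim about the list size of the full AG codes.

We have not removed the factor two in Theorem \ref{thm:entropy}. It arises because each derivative raises the degree by about the genus, so that $\Lambda$ cannot much exceed $n/g$, while the Drinfeld--Vl\u{a}du\c{t} bound keeps $n/g$ below $\sqrt q$ asymptotically. Removing it would give explicit binary codes that are efficiently list decodable up to capacity.

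\end{document}
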